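# Sliding minimal cones in the half-space and boundary regularity of soap films

Claude

*Autonomous unpublished manuscript*

## Introduction

**Historical background.** Taylor [21] proved Plateau's laws for soap films in the model of Almgren [2]. Her theorem has two parts. The two-dimensional minimal cones in $\mathbb R^3$ are the planes and the cones $\mathbf Y$ and $\mathbf T$. Moreover, near each of its points an almost minimal set is a $C^{1,\gamma}$ copy of one of these cones. In this paper we prove both parts at the wall of a container.

**Sliding boundary.** In David's model [8, 9] the points of a film that lie on the wall may move along it but may not leave it. For a film $E$ in a closed domain $\Omega\subset\mathbb R^3$, Cavallotto [4] considered the capillary energy
$$J_\alpha(E)=\mathcal H^2(E\setminus\partial\Omega)+\alpha\,\mathcal H^2(E\cap\partial\Omega),\qquad 0\le\alpha\le1 .$$
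Blow-up leads to cones in $\mathbb R^3_+=\{z\ge0\}$ that slide on $\Gamma=\{z=0\}$.

Fang [14, 15] settled the case of films containing the whole wall, where $\alpha$ plays no role. He also announced, in [14, Remark 3.12], the list of cones for $\alpha=1$. Cavallotto proved the minimality of four families $\mathbf Y_\beta,\overline{\mathbf Y}_\beta,\mathbf W_\beta,\mathbf T_+$ and discarded some other candidates, mostly by numerical experiments. He conjectured that no further cones exist [5], and he expected an analogue of Taylor's regularity theorem, at least in Hölder form, for every $\alpha$.

For a single interface meeting the wall, regularity theorems are known in other models [22, 12, 11, 23]. For a straight wire in place of a wall, the cones containing the wire were recently classified by De Lellis and Glaudo [10].

**The list of cones.** A finite set $W\subset\mathbb R^3$ divides the half-space into the regions
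$$R_w=\{p\in\mathbb R^3_+ : w\cdot p\ge w'\cdot p\ \text{ for all } w'\in W\},\qquad w\in W.$$
Let $C(W)$ be the union of the interfaces between these regions and of the sets $R_w\cap\Gamma$ for which $w$ has height $\alpha$. All our sets are *reduced*, that is, equal to the support of their area measure.

**Theorem A.** *Let $0<\alpha\le1$. Up to rotations about the vertical axis, the non-empty sliding $J_\alpha$-minimal cones in $\mathbb R^3_+$ are exactly the following cones $C(W)$.*

| Cone | $W$ | Range |
|---|---|---|
| $\Gamma$ | one point of height $\alpha$ | all $\alpha$ |
| $\mathbf P_+$, $\mathbf P_+\cup\Gamma$ | ends of a unit segment, heights $(0,0)$, resp. $(\alpha,\alpha)$ | all $\alpha$ |
| $\mathbf P_\alpha$ | ends of a unit segment, heights $(0,\alpha)$ | $\alpha<1$ |
| $\mathbf V_\theta$ | $(\pm\sin\theta,0,0)$, $(0,0,\cos\theta)$ | $0<\theta\le\frac\pi6$, $\cos\theta\le\alpha$ |
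| $\mathbf Y_+$, $\mathbf Y_+\cup\Gamma$ | vertices of a unit equilateral triangle, heights $(0,0,0)$, resp. $(\alpha,\alpha,\alpha)$ | all $\alpha$ |
| $\mathbf Y_\beta$, $\overline{\mathbf Y}_\beta$ | the same with heights $(0,0,\alpha)$, resp. $(0,\alpha,\alpha)$ | $\alpha<\frac{\sqrt3}2$ |
| $\mathbf W_\beta$ | $(0,\pm\frac12,\alpha)$, $(\pm\sqrt{3/4-\alpha^2},0,0)$ | $\frac1{\sqrt2}\le\alpha<\frac{\sqrt3}2$ |
| $\mathbf T_+$ | vertices of a unit regular tetrahedron standing on $\Gamma$ | $\alpha\ge\sqrt{2/3}$ |

Here $\alpha=\frac{\sqrt3}2\cos\beta$, as in [4]. The first four rows are the Cartesian products of [4], and the fifth appears in [14]. Thus Cavallotto's conjecture is true, provided that the fifth row is counted in.

The case $\alpha=0$ reduces to the theorem. If $C$ is $J_0$-minimal then $C\cup\Gamma$ is $J_1$-minimal, so away from the wall $C$ is empty, $\mathbf P_+$ or $\mathbf Y_+$.

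**Regularity.** Taylor's theorem extends to the wall precisely when the contact angle $\arccos\alpha$ exceeds $30^\circ$.

**Theorem B.** *Let $0<\alpha<\sqrt3/2$, let $\partial\Omega$ be of class $C^{1,\kappa}$, and let $E\subset\Omega$ be sliding almost minimal for $J_\alpha$. At every $a\in E\cap\partial\Omega$ the set $E$ has a unique tangent cone $C$, which belongs to the list above. There is a homeomorphism $\Phi$ from a neighbourhood of $0$ in $C$ onto a neighbourhood of $a$ in $E$ such that $\Phi(p)\in\partial\Omega$ if and only if $p\in\Gamma$. For some $\gamma>0$, the map $\Phi$ is of class $C^{1,\gamma}$ on each closed face of $C$, and its differential at $0$ is the identity.*

*For every $\alpha\in[\sqrt3/2,1]$ there is a sliding minimal set in an analytic domain that is not locally homeomorphic to its tangent cone at a point of the wall.*

We do not give a local description of films for $\alpha\ge\sqrt3/2$, beyond the list of their tangent cones.

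**Methods.** We do not enumerate the stationary cones. We pass to a dual convex polyhedron, inflate one region of the cone, and compute the change of energy from the polyhedron. A highest vertex turns out to be the right choice of region.

The duality underlies the paired calibrations of Lawlor and Morgan [17]; see also Sullivan [20]. Logarithmic competitors for particular cones appear in Brakke [3] and in [4]. The closest argument is in [10, part II], where the divergence theorem and a logarithmic cut-off are used to collapse a region onto its medial axis.

The proof of Theorem B follows two classical schemes: excess decay in the manner of De Giorgi and Allard [1], and Reifenberg's epiperimetric inequality [19, 21]. The main additional difficulty is to exclude thin dry tunnels at the foot of a fold.

Chapter 1 contains the definitions and the results that we quote. In Chapter 2 we prove Theorem A. Chapter 3 deals with tangent cones, and in Chapter 4 we prove Theorem B. An inequality for geodesic nets is proved in the Appendix.

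# Chapter 1. Minimal sets

## 1.1 Sliding boundary

We fix $0<\alpha\le1$ and $0<\kappa\le1$, and write $J=J_\alpha$, also viewed as a measure. Points are written $p=(x,y,z)$, the coordinate vectors are $\hat x,\hat y,\hat z$, and $B_r=B(0,r)$. The letters $K$ and $c$ denote positive constants that may change from line to line.

**1 Definition (Sliding deformation).** Let $E\subset\Omega$ be closed, reduced and of locally finite area, and let $B$ be a closed ball. A sliding deformation of $E$ in $B$ is a Lipschitz map $\phi=\phi_1$ that ends a continuous family $\phi_t:E\to\Omega$ such that
1. $\phi_0$ is the identity;
2. $\phi_t$ is the identity outside $B$, and $\phi_t(E\cap B)\subset B$;
3. $\phi_t(E\cap\partial\Omega)\subset\partial\Omega$.

In the half-space the affine homotopy can be used, so only $\phi_1$ has to be checked.

**2 Definition (Almost minimal set).** The set $E$ is sliding almost minimal if, for some $\Lambda\ge0$,
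$$J(E\cap B)\le J(\phi(E)\cap B)+\Lambda r^{2+\kappa}$$
for every sliding deformation in a ball $B$ of radius $r$. It is minimal if $\Lambda=0$.

Theorem B is local, and only small balls near $a$ are used in its proof.

## 1.2 Our setting

For $a\in\partial\Omega$ take orthonormal coordinates centred at $a$ in which, locally, $\Omega=\{z\ge\psi(x,y)\}$ with $\psi(0)=0$ and $\nabla\psi(0)=0$. Let $E_{a,r}\subset\mathbb R^3_+$ be the image of $E$ under $p\mapsto(p-\psi\hat z)/r$.

A *blow-up sequence* is a sequence $E_k=E_{a_k,r_k}$ with $r_k\to0$ and $a_k$ in a compact set, possibly moved by bounded horizontal isometries. Convergence is in the local Hausdorff sense. The limits with $a_k=a$ are the *tangent cones* at $a$.

We use two groups of known results.

**(F1)** Since $\alpha>0$, the sets $E_{a,r}$ are sliding quasiminimal for $\mathcal H^2$, with uniform constants. Hence they are rectifiable and uniformly locally Ahlfors regular, and $\mathcal H^2$ is lower semicontinuous on open sets along convergent blow-up sequences [8, Propositions 4.1 and 4.74, Theorems 5.16 and 10.97]. The same semicontinuity follows for $J=\alpha\mathcal H^2+(1-\alpha)\mathcal H^2\llcorner\{z>0\}$.

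**(F2)** Away from the wall, a limit of almost minimal sets with $\Lambda_k\to0$ is a reduced minimal set, and is locally $C^1$-equivalent to a plane, a $\mathbf Y$ or a $\mathbf T$. Near a point where the limit coincides with a plane or a $\mathbf Y$, the approximating sets eventually consist of one or three faces, which converge to those of the limit in $C^{1,\gamma}$ for some $\gamma>0$. See [21, 6, 7], and [18, Theorem A] for the uniform estimates. In particular, away from the wall a minimal cone is the cone over a locally finite net of geodesic arcs meeting by threes at $120^\circ$.

By the Ahlfors bound, in any fixed ball $E_{a,r}$ is *$\omega$-minimal* with $\omega\le Kr^\kappa$. This means that a deformation in a ball of radius $s$ saves at most $\omega s^2$. Let $X$ be a $C^1$ field supported in the fixed ball and tangent to $\Gamma$. The deformations $\mathrm{id}\pm\sqrt\omega\,X/\|DX\|_\infty$ give
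$$\Big|\int_{E_{a,r}}\operatorname{div}_{E}X\,dJ\Big|\le K\sqrt\omega\,\|DX\|_\infty. \tag{1.1}$$

# Chapter 2. Two-dimensional cones

## 2.1 Characterisation of minimal cones

To a finite set $W$ we associate the polyhedron
$$P=\operatorname{conv}(W)-[0,\infty)\hat z$$
and its *shadow* $P'$, the projection of $P$ on $\Gamma$. We always assume that $W$ is the set of vertices of $P$. Then $R_w$ is the normal cone of $P$ at $w$. The height of $w$ is denoted by $z_w$.

Two vertices are *adjacent* if they span an edge of $P$. In that case $R_w\cap R_{w'}$ is a planar sector, called a *fold*. A vertex is a *corner* if it projects to an extreme point of $P'$. This happens exactly when its *floor* $R_w\cap\Gamma$ has positive area.

**3 Proposition.** *Let $C^+$ be a minimal cone in $\{z>0\}$ with $\mathcal H^2(C^+\cap B_1)<\infty$, and let $\vartheta\ge0$ be a bounded measurable function on $\Gamma$. Assume that*
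$$\int_{C^+}\operatorname{div}_{C^+}X+\int_\Gamma\vartheta\operatorname{div}X=0 \tag{2.1}$$
*for all smooth horizontal fields $X$ with compact support. Then $C^+$ is the part in $\{z>0\}$ of the folds of a finite set $W$. The bounded edges of $P$ have length one, its bounded faces are triangles, and $\vartheta=z_w$ almost everywhere on the floor of each corner $w$.*

*Proof.* We attach a vector $w$ to each component of $\{z>0\}\setminus C^+$, in such a way that crossing a fold in the direction of its unit normal $n$ adds $n$. This is possible because the three normals around a triple ray add up to zero and the half-space is simply connected.

The function $h(p)=w(p)\cdot p$ is continuous, and $D^2h=n\otimes n\,\mathcal H^2\llcorner C^+$. Hence $h$ is convex and equals $\max_w w\cdot p$. As $t\downarrow0$, the function $\partial_zh(\cdot,t)$ decreases to a function $g$ on $\Gamma$. The convergence holds in $L^1_{loc}$, since the area of $C^+$ is locally finite up to $\Gamma$.

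The field $w\operatorname{div}X-(w\cdot\nabla)X$ is divergence free in each component. We integrate it over the part of the component above height $t$ and sum, which gives
$$\int_{C^+\cap\{z>t\}}\operatorname{div}_{C^+}X=-\int_{\{z=t\}}\partial_zh\,\operatorname{div}X .$$
By (2.1), $g-\vartheta$ is constant. After translating all the vectors $w$ vertically, $g=\vartheta$.

In particular $z_w\ge0$ for every $w$. Therefore $w\cdot p\le h(p+\hat z)$ for horizontal $p$. Also $z_w\le h(\hat z)$, so the set $W$ of all the vectors is bounded.

Each triple ray is the outer normal of a unit equilateral triangle lying in the boundary of $\operatorname{conv}W$. This boundary has finite area, so there are finitely many triple rays. A fold that contains no triple ray is a half-plane, and there are finitely many of these too. Thus $W$ is finite. The remaining assertions follow from the construction and from $g=\vartheta$. ∎

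A minimal cone $C$ satisfies (2.1) with $\vartheta=\alpha\mathbf 1_{C\cap\Gamma}$. Consequently $C=C(W)$, and every corner is either *dry* ($z_w=0$) or *wet* ($z_w=\alpha$). The *faces* of $C$ are its folds and its wet floors. From now on $W$ has these properties and those of Proposition 3.

**4 Lemma.** *Let $(U_w)_{w\in W}$ be a partition of $\mathbb R^3_+$ into sets of locally finite perimeter, equal to $(R_w)$ outside a compact subset of an open ball $B$. Let $M_{ww'}$ be its interfaces in $B$, with normal $\nu$ pointing into $U_{w'}$, and let $M_w$ be the trace of $U_w$ on $\Gamma\cap B$. Then*
$$J(C(W)\cap B)=\sum_{\{w,w'\}}\int_{M_{ww'}}(w'-w)\cdot\nu+\sum_w z_w\,\mathcal H^2(M_w).\tag{2.2}$$

*Proof.* By the divergence theorem, the right side is the sum of the fluxes of the constant fields $w$ through $U_w\cap\partial B$. So it does not depend on the partition. For $(R_w)$ we have $\nu=w'-w$, and it equals the left side. ∎

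## 2.2 Minimal cones

The minimality of the cones in the table is due to [4] and [14]. We give a common proof, which is needed again in Section 4.3.

**5 Proposition.** *The cones of Theorem A are minimal.*

*Proof.* In every case $\operatorname{diam}W\le1$ and $0\le z_w\le\alpha$ for all $w$.

Let $F=\phi(C)$, where $\phi$ acts in a ball. The deformation extends by reflection to the union of $C$ with its mirror image in $\Gamma$. By Borsuk's theorem [13, XVII.4.3], points outside the ball that are separated by the doubled cone remain separated by the double of $F$. Hence a component of $\mathbb R^3_+\setminus F$ that leaves the ball meets only one $R_w$ outside it, and it can meet $\Gamma$ only if $w$ is a dry corner. We assign this component to $U_w$.

The other components are assigned to a dry corner. If there is none, then $F\supset\Gamma$, and we assign them to any vertex.

Now $M_{ww'}\subset F\setminus\Gamma$, and $M_w\subset F$ whenever $z_w>0$. So the right side of (2.2) is at most $J(F\cap B)$. ∎

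## 2.3 Non-minimal cones

In this section $C=C(W)$ is minimal, and we show that $W$ is in the table.

We begin with a consequence of the Gauss–Bonnet formula. Suppose that $P'$ is two-dimensional. Let $w$ be a dry corner that belongs to $k\ge1$ triangles, and let $u,u'$ be its two neighbours over $\partial P'$. The spherical polygon cut out by $R_w$ has $k$ angles equal to $2\pi/3$, and the angles $\arccos z_u$ and $\arccos z_{u'}$ on the equator. Its area is positive, so
$$\arccos z_u+\arccos z_{u'}>k\pi/3.\tag{2.3}$$

**6 Lemma.** *If $P'$ is a point or a segment, then $C$ is empty or belongs to the first four rows of the table. Otherwise every vertex over $\partial P'$ is a corner.*

*Proof.* Suppose that a chain of $j\ge2$ edges lies over a side of $P'$, or over $P'$ itself if this is a segment. The corresponding folds share a horizontal ray, along which $C$ is a product $L\times\mathbb R$. By scaling, this product is minimal. So $L$ is minimal in the half-plane: a better competitor, used along a long segment, would gain in proportion to the length and could be joined to the identity at bounded cost.

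We argue as in [4, Chapter 2]. Two branches at an angle smaller than $120^\circ$ can be pinched. Hence $j=2$, and the two branches have inclinations with $\theta_1+\theta_2\le\pi/3$. Now slide the foot of one branch outwards, leaving a segment on the wall. The derivative of the energy is $-\cos\theta_i$ if the wall under the branch is wet, and $\alpha-\cos\theta_i$ if it is dry. So both ends of the chain are dry, and its middle vertex $v$ satisfies
$$\sqrt3/2\le z_v=\cos\theta_1=\cos\theta_2\le\alpha .$$
This proves the first assertion.

Suppose that $P'$ is two-dimensional and that such a chain exists. Let $w$ be one of its ends, and let $u\ne v$ be the other neighbour of $w$ over $\partial P'$. Either $u$ is dry or $z_u\ge\sqrt3/2$. Since $\arccos z_v\le\pi/6$, inequality (2.3) forces $z_u=0$ and $k=1$. Then $uwv$ is a unit triangle with one side on $\Gamma$ and a vertex at height at least $\sqrt3/2$. It is therefore vertical, which is impossible for a bounded face of $P$. ∎

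From now on $P'$ is two-dimensional. A vertex that is not a corner projects to the interior of $P'$ and is called *inner*. The two-dimensional faces of $P$ are triangles and vertical half-strips under a single edge. It follows that
$$R_v\cap R_w=\{0\}\ \text{ if $v\ne w$ are not adjacent},\qquad R_v\cap\Gamma=\{0\}\ \text{ if $v$ is inner}.\tag{2.4}$$

**7 Lemma (Inflating a region).** *Let $v\in W$. There are numbers $A_w>0$, indexed by the vertices $w\neq v$ not adjacent to $v$, and a number $A$, positive if $v$ is inner and zero otherwise, such that*
$$\sum_w\big(1-|w-v|\big)A_w+(\alpha-z_v)A\ge0.\tag{2.5}$$

*Proof.* Put $G(p)=\max_{w\ne v}(w-v)\cdot p$. Choose a unit vector $d$ with $G(d)<0$, horizontal if $v$ is a corner and pointing upwards otherwise. The function $t\mapsto G(p-td)$ increases, with slopes between two positive constants.

Let $\eta:d^\perp\to[0,1]$ be smooth, with compact support and small gradient. Extend it to be constant along $d$. We consider the partition of $\mathbb R^3_+$ given by
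$$U_v=\{G<\eta\},\qquad U_w=R_w\cap\{G>\eta\}\quad(w\ne v).$$
It differs from $(R_w)$ in a bounded set. Let $F$ be the union of $C\cap\{G\ge\eta\}$, of $\mathbb R^3_+\cap\{G=\eta\}$ and, unless $v$ is a dry corner, of $\Gamma\cap\{G\le\eta\}$.

We claim that $F$ contains a sliding deformation of $C$. Define Lipschitz functions $t_0\le t_1$ by $G(p-t_0d)=0$ and $G(p-t_1d)=\eta(p)$, and set
$$\tau=(t_1-t_0-|t_0|)^+,\qquad \phi(p)=p-\tau(p)\,d .$$
If $v$ is inner, we replace $\tau$ by $\min\{\tau,\ z/(d\cdot\hat z)\}$, so that points stop at the wall. The function $\tau$ has compact support, and $\phi$ maps the wall to the wall.

A point with $G\ge\eta$ is fixed. A point with $0\le G<\eta$ goes to $\{G=\eta\}$, unless $v$ is inner and it stops on $\Gamma\cap\{G\le\eta\}$. Points of $C$ with $G<0$ exist only if $v$ is a wet corner, and they stay in $\Gamma\cap\{G\le\eta\}$. This proves the claim.

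The interface between $U_v$ and $U_w$ is $S_w=R_w\cap\{(w-v)\cdot p=\eta\}$, and its normal $\nu$ is parallel to $w-v-\nabla\eta$. All other interfaces lie in the old folds. Minimality and (2.2) give
$$0\le\sum_{w\ne v}\int_{S_w}\big(1-(w-v)\cdot\nu\big)+(\alpha-z_v)A,\tag{2.6}$$
where $A=\mathcal H^2(\Gamma\cap\{G\le\eta\})$ if $v$ is inner and $A=0$ otherwise.

By (2.4), the set $R_w\cap\{G\le1\}$ is bounded when $w$ is not adjacent to $v$, and $\Gamma\cap\{G\le1\}$ is bounded when $v$ is inner. We require $\eta=1$ near these sets. Then $A$ does not depend on $\eta$. For non-adjacent $w$, the set $S_w$ is a fixed polygon of area $A_w>0$, and it contributes $(1-|w-v|)A_w$ to (2.6).

For adjacent $w$ the integrand is $\frac12|\nu-(w-v)|^2\le2|\nabla\eta|^2$. Since $\{G=\eta\}$ is a uniformly Lipschitz graph over $d^\perp$, these terms add up to at most $K\int_{d^\perp}|\nabla\eta|^2$. A logarithmic cut-off in the plane $d^\perp$ makes this arbitrarily small. ∎

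Non-adjacent vertices can be at distance less than one, as in $\mathbf W_\beta$. The next lemma finds a vertex for which this does not happen.

**8 Lemma.** *If $v$ is a highest vertex and $w\ne v$ is not adjacent to $v$, then $|w-v|\ge\sqrt{3/2}$.*

*Proof.* The triangles form the graph of a concave function on $P'$. Consider the path on this graph that joins $v$ to $w$ above a straight segment. Its height is concave and maximal at the start, hence monotone. So its length is at most the sum of the horizontal and vertical displacements, which is at most $\sqrt2\,|w-v|$.

Let $\lambda$ be affine on each triangle, with $\lambda(v)=1$, $\lambda(w)=-1$, and $\lambda=0$ at the other vertices. No triangle contains both $v$ and $w$, so the slope of $\lambda$ is at most $2/\sqrt3$. The path therefore has length at least $\sqrt3$. ∎

*Proof of Theorem A.* By Proposition 5 and Lemma 6, it remains to identify the minimal cones with a two-dimensional shadow.

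*Case 1: all corners are dry.* By (2.3), each corner belongs to one or two triangles. If some corner belongs to only one, this triangle is a horizontal face of $P$ at height $0$. It then contains all the corners, and $C=\mathbf Y_+$.

Otherwise the triangles on two consecutive boundary edges have the same third vertex. This vertex $v$ is thus common to all boundary edges, and the top of $P$ is a pyramid with apex $v$ over a regular polygon with unit sides. If the polygon has four or more sides, its diagonals are longer than one, and (2.5) fails at a corner. So $C=\mathbf T_+$, and (2.5) at the apex gives $\alpha\ge z_v=\sqrt{2/3}$.

*Case 2: some corner is wet.* A highest vertex has height at least $\alpha$. By Lemmas 7 and 8, it has height exactly $\alpha$ and is adjacent to all other vertices. Hence every wet corner $v$ is a highest vertex and is adjacent to all other vertices.

We claim that $v$ belongs to every triangle. Otherwise $v$ and a triangle form a regular tetrahedron whose six edges are edges of $P$. Their projections do not cross, so one vertex $u$ projects inside the triangle formed by the projections of the other three. We have $u\ne v$, because $v$ is a corner. Being a vertex of $P$, the point $u$ lies above the other three's plane. So $-\hat z$ is a positive combination of the three edge vectors issuing from $u$. These have positive mutual scalar products, so all three point downwards. Then $z_u>z_v$, a contradiction.

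An edge belongs to at most two triangles, and an inner vertex belongs to at least three. The claim therefore shows that all vertices are corners.

If there is one triangle, $C$ is $\mathbf Y_\beta$, $\overline{\mathbf Y}_\beta$ or $\mathbf Y_+\cup\Gamma$. In the first two cases $\alpha<\sqrt3/2$, since the triangle is not vertical.

If there are several triangles, there are at most two wet corners. If there are two, there are exactly two triangles, and $C=\mathbf W_\beta$ with $\alpha<\sqrt3/2$. Inequality (2.5) at a dry corner gives $2\sqrt{3/4-\alpha^2}\le1$, that is, $\alpha\ge1/\sqrt2$.

Finally, suppose that $v$ is the only wet corner. The dry corners $w_0,\dots,w_k$, with $k\ge2$, follow one another at unit distance on a circle centred below $v$. They lie in an open half-circle, because $v$ is a corner. Hence $|w_j-w_0|>1$ for $j\ge2$, and (2.5) fails at $w_0$. ∎

# Chapter 3. Tangent cones

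Let $E$ be almost minimal and let $a\in E\cap\partial\Omega$. Put $\Theta(r)=J(E_{a,r}\cap B_1)$. Let $\ell(r)$ be the length of $E_{a,r}\cap\partial B_1$, counted with weight $\alpha$ on $\Gamma$. We write $\sigma=|\nu\cdot p|/|p|$, where $\nu$ is the unit normal.

**9 Lemma.** *For small $s<r$,*
$$\Theta(r)-\Theta(s)=\int_s^r\big(\ell(t)-2\Theta(t)\big)\frac{dt}t+\int_{E_{a,1}\cap B_r\setminus B_s}\frac{1-\sqrt{1-\sigma^2}}{|p|^2}\,dJ,\tag{3.1}$$
*and $\ell(r)\ge2\Theta(r)-Kr^\kappa$ for almost every $r$. In particular $\Theta_0=\lim_{r\to0}\Theta(r)$ exists.*

*Proof.* The identity is the coarea formula for the function $|p|$. For the inequality, collapse $B_{1-\delta}$ to the origin and stretch the remaining shell radially onto $B_1$. By the area and coarea formulas, for almost every $r$ the image of $E_{a,r}\cap B_1$ has energy at most $\ell(r)/2+o(1)$ as $\delta\to0$. ∎

Let $C$ be a polyhedral cone. Triangulate $\mathbb R^3_+$ so that $\Gamma$ and $C$ are full subcomplexes. The usual retraction of a regular neighbourhood of $C$ preserves simplices. We obtain a locally Lipschitz retraction $\rho$ of a neighbourhood of $C$ onto $C$ that maps the wall to the wall.

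**10 Lemma.** *Let a blow-up sequence converge in $B_m$ to a polyhedral cone $C$, and let $s<t<m$. Let $g_k:E_k\cap B_t\to\mathbb R^3_+$ be Lipschitz maps that send the wall to the wall, agree with $\rho$ outside $B_s$, and send $E_k\cap B_s$ into $B_t$. Then*
$$J(C\cap B_t)\le J(E_k\cap B_t)+o(1)\le J\big(g_k(E_k\cap B_t)\big)+o(1).$$

*Proof.* The first inequality is (F1). For the second, we may assume that $J\llcorner E_k$ converges to a measure $\mu$. Extend $g_k$ by $\rho$ up to radius $t+\delta$, and interpolate linearly to the identity between the radii $t+\delta$ and $t+2\delta$. Since $|\rho-\mathrm{id}|\to0$ on $E_k$, for large $k$ the interpolation has a Lipschitz constant independent of $\delta$. In the limit, the added energy is at most $K\delta+K\mu(B_{t+3\delta}\setminus\overline B_t)$. This tends to zero with $\delta$. ∎

**11 Proposition.** *Every tangent cone $C$ at $a$ is a minimal cone, and $J(C\cap B_1)=\Theta_0$.*

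*Proof.* Let $V$ be a limit of the varifolds associated with $E_k$ and $J$, and let $\mu$ be its weight. By Ahlfors regularity, $C=\operatorname{spt}\mu$ and $\mu\llcorner\Gamma=\vartheta\mathcal H^2$ with $\vartheta$ bounded. By (1.1), $V$ is stationary for fields tangent to $\Gamma$.

By Lemma 9, $V$-almost every tangent plane contains the radial direction. Testing with $\varphi(p)p$ gives $\int(2\varphi+p\cdot\nabla\varphi)\,d\mu=0$. So $\mu$ is homogeneous and $C$ is a cone. By (F2), in $\{z>0\}$ the cone is minimal and $V$ is its varifold with multiplicity one.

Next test with $\varphi(p)\,\delta g(z/\delta)\hat z$, where $g$ has compact support, $g(0)=0$ and $g'(0)=1$. Letting $\delta\to0$ shows that the tangent planes of $V$ on $\Gamma$ are horizontal. Thus (2.1) holds, and $C$ is polyhedral by Proposition 3.

We now apply Lemma 10. With $g_k=\rho$ it gives $J(C\cap B_1)=\Theta_0$. With $g_k=\phi\circ\rho$, where $\phi$ is any sliding deformation of $C$, it gives minimality. ∎

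From now on $\alpha<1$. For a set $E$ in the half-space we write $\Sigma=E\setminus\Gamma$.

**12 Lemma.** *There is $\varepsilon_0>0$ with the following property for the sets $E=E_{a,r}$ with $r$ small. If $p\in\Gamma$ and $E\cap B(p,s)\subset\{z\le\varepsilon_0s\}$, then $E\cap B(p,s/2)$ is either empty or equal to $\Gamma\cap B(p,s/2)$.*

*Proof.* Rescale so that the ball is $B_1$, and suppose that $E\cap B_1\subset\{z\le\varepsilon\}$. Put $A(t)=\mathcal H^2(\Sigma\cap B_t)$. Project $E\cap B_t$ vertically onto $\Gamma$, and interpolate to the identity in $B_{t+\varepsilon}\setminus B_t$. This map has a bounded Lipschitz constant and fixes the wall, so
$$(1-\alpha)A(t)\le K\big(A(t+\varepsilon)-A(t)\big)+\omega .$$
Iteration gives $A(3/4)\le K\exp(-c/\varepsilon)+K\omega$. A point of $E\cap B_{1/2}$ above height $\varepsilon/2$ would give $A(3/4)\ge c\varepsilon^2$. We fix $\varepsilon$ small and then take $\omega$ small. The hypothesis then passes from any ball centred on $\Gamma$ to the concentric ball of half the radius.

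With $\varepsilon_0=\varepsilon/2$ this can be iterated at every centre in $\Gamma\cap B_{1/2}$. Hence $E\cap B_{1/2}\subset\Gamma$.

Suppose that $E$ has a boundary point relative to this disc. A small disc about that point contains a point outside $E$, and radial projection from the latter removes all the area in the small disc. This contradicts Ahlfors regularity when $\omega$ is small. ∎

By Lemma 12, a ball of radius $s$ centred on $\overline\Sigma$ contains a point of $E$ at height at least $cs$. With (F1) this gives
$$\mathcal H^2(\Sigma\cap B(p,s))\ge cs^2\qquad\text{for } p\in\overline\Sigma .\tag{3.2}$$

# Chapter 4. Boundary regularity

In Sections 4.1 and 4.2 we assume $0<\alpha<\sqrt3/2$. By Theorem A there are then finitely many minimal cones up to rotation, and none of them is a $\mathbf V_\theta$.

## 4.1 Cones with one fold

Fix $z_\pm\in\{0,\alpha\}$. We consider affine functions $f$ whose gradient $n$ is a unit vector with $n\cdot\hat z=z_+-z_-$. Let $C_f$ be the union of $\{f=0\}\cap\mathbb R^3_+$ and of those half-planes $\Gamma\cap\{\pm f\ge0\}$ for which $z_\pm=\alpha$. These sets are the horizontal isometric copies of $\mathbf P_+$, $\mathbf P_+\cup\Gamma$ and $\mathbf P_\alpha$.

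After a horizontal isometry, $f$ is *normalised*: $f(0)=0$, $n\cdot\hat y=0$ and $n\cdot\hat x>0$. We then put
$$d=\frac{\hat x}{n\cdot\hat x},\qquad D_t=\{(y,z):|y|<t,\ 0\le z<t\},\qquad Q_t=\{|f|<1,\ (y,z)\in D_t\}.$$
Fix $m$ such that $Q_5\subset B_{m/4}$.

Let a blow-up sequence converge to $C_f$ in $B_m$, with $f$ normalised. We often drop the index $k$. By Lemma 12, in $B_{m/2}$ the set $\Sigma$ lies in a slab $\{|f|\le o(1)\}$, and $E=C_f$ outside this slab.

In each slice $\Pi=Q_3\cap\{y=y_0\}$, let $U_\pm$ be the component of $\Pi\setminus E$ that contains $\{\pm f>\frac12,\ z>0\}$. Let $U_0$ be the union of the other components. It contains the possible tunnels.

**13 Lemma.** *For large $k$, in every slice $U_+\ne U_-$, and $U_\pm$ does not meet $\Gamma$ if $z_\pm=\alpha$.*

*Proof.* Write $C_f=L\times\mathbb R\hat y$, and choose $\rho$ so that it preserves $y$. If the lemma fails, some slice contains a simple polygonal path that misses $E$ and is of one of two kinds.

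(i) It joins the two sides $\{f=\pm1\}$ within $\{z>0\}$. Let $H$ be the part of the slice of $Q_5$ above the path. Let $q,q'$ be the points of $L$ at heights $4$ and $7/2$.

(ii) It joins a side $\{f=\pm1\}$ with $z_\pm=\alpha$ to a point of $\Gamma$ in the slab, and otherwise stays in $\{z>0\}$. Let $H$ be the closed part of the slice between the path and the wall. Let $q,q'$ be the points of the wall with $f=\pm\frac12$ and $f=\pm\frac14$.

In both cases we modify $\rho$ on this slice of $E$. A point of $H$ is sent to $q$, unless $\rho$ sends it beyond $q$ on the same branch of $L$. The new map is Lipschitz, because $E$ stays away from the path. It sends the wall to the wall and omits $q'$.

The same path misses $E$ in all sufficiently close slices. In these slices we interpolate back to $\rho$ along the tree $L$. This gives a Lipschitz map from $E$ to $C_f$ that omits $q'$.

Finally, compose it with the radial projection from $q'$ in the disc of radius $1/8$ about $q'$ in its face. The image now omits a disc of fixed area, which contradicts Lemma 10. ∎

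We now measure how far $E$ is from being calibrated. Set $w_-=z_-\hat z$ and $w_+=w_-+n$, and let $w_0$ be the projection on $\Gamma$ of their midpoint. Then
$$|w_\pm-w_0|^2\le\tfrac14+\alpha^2<1.\tag{4.1}$$
It is this inequality that makes tunnels too expensive.

Near almost every point, $\Sigma$ is a $C^1$ surface. Suppose that it is transversal to the slice there and lies between $U_i$ and $U_j$. We then orient $\nu$ towards $U_j$ and set $\xi=(w_j-w_i)\cdot\nu$. Elsewhere on $\Sigma$ we set $\xi=0$. On $\Gamma$ we set $\xi=w_i\cdot\hat z$ on the trace of $U_i$. In $Q_3$ define the measure
$$\mathcal D=(1-\xi)\,\mathcal H^2\llcorner\Sigma+(\alpha\mathbf 1_E-\xi)\,\mathcal H^2\llcorner\Gamma .$$
The second term is non-negative by Lemma 13. Let $M$ be the part of $\Sigma$ between $U_-$ and $U_+$, oriented towards $U_+$. By (4.1),
$$\mathcal D\ge\tfrac12|\nu-n|^2\,\mathcal H^2\llcorner M+c\,\mathcal H^2\llcorner(\Sigma\setminus M).\tag{4.2}$$

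The vectors $w_i$ are parallel to the slices. So the coarea formula and the divergence theorem in each slice show, as in Lemma 4, that $J(E\cap Q_3)-\mathcal D(Q_3)$ depends only on the partitions near the top and the lateral sides of the slices.

**14 Lemma.** *For large $k$,*
$$\mathcal D(Q_1)\le K\int_{\Sigma\cap Q_2}f^2+K\omega .$$

*Proof.* Let $1\le s<t\le2$. Choose a smooth function $\zeta(y,z)$ with values in $[0,1]$ that equals one exactly on $\overline D_s$, vanishes outside $D_t$, and satisfies $|\nabla\zeta|\le K/(t-s)$. Put
$$\phi(p)=p-\zeta\,\lambda(f)\,d,\qquad\lambda(f)=\operatorname{sign}(f)\min\{|f|,(1-|f|)^+\}.$$
This map preserves the wall and the slices. It sends $E\cap\overline Q_s$ into $C_f$, and it is a locally bi-Lipschitz homeomorphism where $\zeta<1$.

We give the set $\phi(E)\cup(C_f\cap\overline Q_s)$ the partition of $C_f$ in $\overline Q_s$, and the transported partition elsewhere. Its measure $\mathcal D'$ vanishes on $\overline Q_s$ and agrees with $\mathcal D$ outside $Q_t$. Almost minimality and the remark before the lemma give
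$$\mathcal D(Q_t)\le\mathcal D'(Q_t\setminus\overline Q_s)+K\omega .$$

On the wall, $\mathcal D$ is carried by the slab, where $\phi$ multiplies it by $1-\zeta$. On $\Sigma$, the cofactor matrix of $D\phi$ sends $\nu$ to
$$\nu'=(1-\zeta)\nu+(d\cdot\nu)(\zeta n+f\nabla\zeta),$$
so that $|\nu'-n|\le K|\nu-n|+K|f\nabla\zeta|$. Pulled back to $M$, the density of $\mathcal D'$ is $|\nu'|-n\cdot\nu'\le\frac12|\nu'-n|^2$. Pulled back to $\Sigma\setminus M$, it is at most $2|\nu'|\le K+K|f\nabla\zeta|^2$. By (4.2),
$$\mathcal D(Q_s)\le K\,\mathcal D(Q_t\setminus Q_s)+\frac K{(t-s)^2}\int_{\Sigma\cap Q_2}f^2+K\omega .$$
Add $K\mathcal D(Q_s)$ to both sides and divide by $K+1$. The term $\frac K{K+1}\mathcal D(Q_t)$ is then absorbed by the usual iteration [16, Lemma 6.1]. ∎

We say that $E_{a,r}$ is *$(f,e)$-flat* if
$$0\in\overline\Sigma,\qquad r^\kappa\le e^4,\qquad\int_{\Sigma\cap B_{2m}}f^2\le e,$$
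and $E_{a,r}=C_f$ on $\Gamma\cap B_m\cap\{|f|\ge\frac12\}$. Here $f$ need not be normalised. For small $e$, (3.2) gives
$$|f|\le Ke^{1/4}\quad\text{on }\overline\Sigma\cap B_m .\tag{4.3}$$
By Lemma 12, $E_{a,r}=C_f$ in $B_m$ outside this slab.

**15 Lemma.** *There are $\tau\in(0,1)$ and $e_0>0$ such that, if $E_{a,r}$ is $(f,e)$-flat and $e\le e_0$, then $E_{a,\tau r}$ is $(f',\tau^{\kappa/4}e)$-flat for some $f'$ with $|\nabla f'-\nabla f|\le K\sqrt e$.*

*Proof.* It suffices to prove the conclusion along a subsequence of any sequence with $e=e_k\to0$, with $\tau$ and $K$ independent of the sequence. We normalise $f$, which moves the centre by $o(1)$.

In $B_m\cap\{z>0\}$, any limit of the sets is contained in $\{f=0\}$. It is non-empty by Lemma 12, and it is open in this half-disc by (F2). So the sequence converges to $C_f$ in $B_m$. Lemma 14 and (4.2) give
$$\int_{M\cap Q_1}|\nu-n|^2+\mathcal H^2\big((\Sigma\setminus M)\cap Q_1\big)\le Ke.\tag{4.4}$$
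The error in (1.1) is $O(e^2)$.

Fix $\delta>0$. By (F2), above height $\delta$ the set $\Sigma$ is a graph $\{f=u_k(y,z)\}$ with $u_k\to0$ in $C^1$. By (4.4), a subsequence of $u_k/\sqrt e$ converges weakly in $H^1$, away from the wall, to a function $v$ with $\|v\|_{H^1(D_1)}\le K$. By Ahlfors regularity,
$$\mathcal H^2(\Sigma\cap Q_1\cap\{z<\delta\})\le K\delta+o(1).\tag{4.5}$$

*The limit equation.* Let $\varphi(y,z)$ be smooth and compactly supported in $D_1$. It need not vanish at $z=0$. Use in (1.1) the field $\varphi\,\chi(f)\hat x$, where $\chi$ is supported in $(-1,1)$ and equals one on $[-\frac12,\frac12]$.

The contribution of $\Sigma$ is $-\int_\Sigma(\nu\cdot\hat x)(\nu\cdot\nabla\varphi)$. The contribution of the wall is
$$(z_--z_+)\int\varphi(y,0)\,dy=\int_{D_1}n\cdot\nabla\varphi=\int_M(\nu\cdot\hat x)(n\cdot\nabla\varphi)+O(e).$$
The last equality follows from (4.4) and the divergence theorem for the field $(n\cdot\nabla\varphi)\hat x$ on the sets $U_+$. Hence
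$$\int_M(\nu\cdot\hat x)\,(\nu-n)\cdot\nabla\varphi=O(e).$$

Divide by $\sqrt e$. By (4.4) and (4.5), the part below height $\delta$ is at most $K\sqrt\delta+o(1)$. Above that height, $\nu-n=-\nabla^Tu_k+O(|\nabla u_k|^2)$, where $\nabla^T$ is the gradient along $\{f=0\}$. Letting $k\to\infty$ and then $\delta\to0$, we obtain $\int\nabla^Tv\cdot\nabla^T\varphi=0$.

Thus $v$, seen as a function on the fold, is harmonic and satisfies the Neumann condition. By reflection,
$$|v-v(0)-\partial_yv(0)\,y|\le K(y^2+z^2)\ \text{ in }D_{1/2},\qquad|v(0)|+|\partial_yv(0)|\le K.\tag{4.6}$$

*No concentration at the wall.* Use in (1.1) the field $\chi f^2g(z)\hat z$. Now $\chi$ is a cut-off between $Q_{1/2}$ and $Q_1$, and $g$ is smooth, with $g(z)=z$ on $[0,\delta]$, $0\le g'\le1$ and $g\le2\delta$. The wall does not contribute, and we obtain
$$\int_{\Sigma\cap Q_{1/2}\cap\{z<\delta\}}f^2|\nabla^\Sigma z|^2\le K\delta\int_{\Sigma\cap Q_1}\big(f^2+|\nabla^\Sigma f|^2\big)+Ke^2 .$$
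Since $n$ is not vertical, $|\nabla^\Sigma z|^2+|\nabla^\Sigma f|^2\ge c$. With (4.3) and (4.4) it follows that
$$\int_{\Sigma\cap Q_{1/2}\cap\{z<\delta\}}f^2\le(K\delta+o(1))\,e.\tag{4.7}$$

*Conclusion.* A horizontal rotation and translation of size $O(\sqrt e)$ turn $f$ into
$$\tilde f=f-\sqrt e\,\big(v(0)+\partial_yv(0)\,y\big)+O(e).$$
By (4.5), (4.6) and (4.7), the integral of $\tilde f^2$ over $\Sigma\cap B_{3m\tau}$ is at most $(K\tau^6+o(1))e$. We rescale $\tilde f$ by $\tau$ about the original centre to obtain $f'$. This multiplies the integral by $\tau^{-4}$, and we fix $\tau$ so that $K\tau^2<\tau$. The other conditions of flatness are inherited. ∎

**16 Proposition.** *Let a blow-up sequence converge to $C_f$ near a point of $\Gamma\cap\{f=0\}$, with $f$ normalised. In a smaller neighbourhood and for large $k$, the set $\overline\Sigma_k$ is a graph $\{f=u_k(y,z),\ z\ge0\}$, where $u_k\to0$ in $C^{1,\gamma}$ for some $\gamma>0$. On each side of the graph, the wall is contained in $E_k$ or disjoint from it, as it is for $C_f$.*

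*Proof.* By Lemma 13, every nearby line in $\mathbb R^3_+$ parallel to $\hat x$ meets $\overline\Sigma$.

At each nearby point $b\in\overline\Sigma\cap\Gamma$ the set is flat at a fixed scale, with $e=o(1)$. The change of chart between two centres is $o(1)$-close to an isometry in $C^{1,\kappa}$. We iterate Lemma 15 and use (4.3) at each scale. This gives a unit vector $n_b=n+o(1)$ such that
$$|n_b\cdot(p-b)|\le o(1)\,|p-b|^{1+\kappa/16}\qquad\text{for all nearby }p\in\overline\Sigma .\tag{4.8}$$

Let $p\in\Sigma$ have height $z$, and choose $b$ with the same $y$ coordinate. By (4.8), $|p-b|\le Kz$. So in $B(p,z/2)$ the set lies within $o(1)z^{1+\kappa/16}$ of a plane normal to $n_b$. By (F2) it is a graph in $B(p,cz)$, with a scale-invariant $C^{1,\gamma}$ bound. Interpolating between these two bounds and decreasing $\gamma$, we get
$$|\nu(p)-n_b|\le o(1)z^\gamma,\qquad|\nu(p)-\nu(p')|\le o(1)|p-p'|^\gamma\quad\text{if }|p-p'|\le cz .$$

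The first estimate holds for every contact point $b$ with $|p-b|\le Kz$. Applied at a point $p$ of height $|b-b'|$, it gives $|n_b-n_{b'}|\le o(1)|b-b'|^\gamma$. Hence $\nu$ is Hölder continuous up to the wall, with constant $o(1)$.

By (4.8), two points of $\overline\Sigma$ with the same $(y,z)$ are at distance at most $o(1)z$, so they coincide. Thus $\overline\Sigma$ is the required graph. The last assertion follows from Lemma 12. ∎

## 4.2 Cones with triple lines

Let $a\in E\cap\partial\Omega$. If $\Gamma$ is a tangent cone at $a$, Lemma 12 shows that $E=\partial\Omega$ near $a$. If a tangent cone has one fold, Proposition 16 proves Theorem B at $a$: in the flattened chart we take $\Phi(p)=p+u(y,z)d$.

We may therefore assume that all tangent cones at $a$ have triple lines. Away from the origin, such a cone is locally a plane, a $\mathbf Y$, the wall, or a set $C_f$. By (F2), Lemma 12 and Proposition 16, for all small $r$ the set $E_{a,r}$ is face by face $C^{1,\gamma}$-close to a tangent cone in $B_4\setminus B_{1/4}$.

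**17 Lemma.** *For all small $r$,*
$$2\Theta(r)\le\ell(r)-c\big(\ell(r)-2\Theta_0\big)+Kr^\kappa .$$

*Proof.* The set $N=E_{a,r}\cap\partial B_1$ is a net of $C^1$ arcs, close to the net of a tangent cone. Let $q$ be the collection of its vertices, and let $\mathcal L(q)$ be the weighted length of the geodesic net with these vertices. We construct a Lipschitz map $F:[0,1]\times N\to\overline B_1\cap\mathbb R^3_+$ that sends the wall to the wall, with $F(0,\cdot)=0$ and $F(1,\cdot)=\mathrm{id}$.

*The outer part.* Consider an arc of $N$. Let $\bar g:[0,l]\to\partial B_1$ be the unit-speed geodesic with the same ends, and let $g=\bar g+u$ parametrise the arc with constant speed. Write $l+\delta$ for its length. On wet arcs $u=0$.

The regions $R_w$ contain no lines, so $l\le\pi-c$. We also have $\|u\|\le(l/\pi)\|u'\|$ in $L^2$. Since $|g|=1$ and $\bar g''=-\bar g$,
$$\int\bar g'\cdot u'=\int\bar g\cdot u=-\tfrac12\|u\|^2,\qquad\text{hence}\qquad\|u'\|^2-\|u\|^2=2\delta+\delta^2/l .$$

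For $t_0\le t\le1$ put $F=t\bar g+\lambda(t)u$, where $\lambda=(t-t_0)/(1-t_0)$. Area is at most half the Dirichlet integral in the polar coordinates $(t,s)$. So this piece has area at most
$$\frac l2(1-t_0^2)+\frac12\Big(\int_{t_0}^1\lambda'^2\,t\,dt-1\Big)\|u\|^2+\frac12\Big(\int_{t_0}^1\frac{\lambda^2}t\,dt\Big)\|u'\|^2 .$$
The two integrals equal $\frac12+t_0+o(t_0)$ and $\frac12-t_0+o(t_0)$. We fix $t_0$ small. For small $\delta$ the last two terms then add up to at most $\frac12(1-t_0)\delta$. Summing over the arcs, the outer part has energy at most
$$\tfrac12(1-t_0^2)\,\mathcal L(q)+\tfrac12(1-t_0)\big(\ell-\mathcal L(q)\big).$$

*The inner part.* For $t\le t_0$, let $F(t,\cdot)$ be $t$ times the geodesic net with vertices
$$q(t)=q-\varepsilon(1-t/t_0)\nabla\mathcal L(q),$$
in local coordinates that keep the equatorial vertices on the equator. For a small fixed $\varepsilon$, the energy of this part is at most
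$$\int_0^{t_0}t\,\mathcal L(q(t))\big(1+K\varepsilon^2|\nabla\mathcal L(q)|^2\big)\,dt\le\tfrac12t_0^2\,\mathcal L(q)-c|\nabla\mathcal L(q)|^2 .$$

*The deformation.* Let $\rho_N$ be a Lipschitz retraction of a neighbourhood of $N$ in the hemisphere onto $N$ that sends the equator to the equator. Put $\phi(p)=F\big(t(|p|),\rho_N(p/|p|)\big)$, where $t$ increases from $0$ to $1$ in a thin shell inside $\partial B_1$, and put $\phi=0$ on the rest of $B_1$. Since $E_{a,r}$ is transversal to the sphere, $\phi$ extends by the identity to a sliding deformation. Therefore
$$2\Theta\le\ell-t_0\big(\ell-\mathcal L(q)\big)-c|\nabla\mathcal L(q)|^2+Kr^\kappa .$$
We have $\ell\ge\mathcal L(q)$, and Lemma 18 of the Appendix gives $\mathcal L(q)-2\Theta_0\le K|\nabla\mathcal L(q)|^2$. The lemma follows. ∎

*Proof of the first part of Theorem B.* Lemma 17 gives $\ell-2\Theta\ge c(\Theta-\Theta_0)-Kr^\kappa$, and we may take $c<\kappa$. By (3.1), the function $r^{-c}(\Theta-\Theta_0)+Kr^{\kappa-c}$ is non-decreasing. So $\Theta(r)-\Theta_0\le Kr^c$. Using (3.1) again,
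$$\int_{E_{a,r}\cap B_2\setminus B_{1/2}}\sigma^2\le Kr^c .$$
The faces are uniformly $C^{1,\gamma}$ in this annulus. Hence $\sigma\le Kr^c$ pointwise, with a smaller $c$.

As $\log r$ varies, the arcs of $E_{a,r}\cap\partial B_1$ thus move with normal speed at most $Kr^c$. The same bound holds for the speed of the vertices, which are transversal intersections of two arcs, or of an arc with the equator. Integrating, we find that the nets converge at the rate $r^c$. So the tangent cone $C$ is unique.

By interpolation, the faces of $E_{a,r}$ in the annulus converge to those of $C$ in $C^{1,\gamma/2}$, again at a power rate. We scale back and decrease $\gamma$. The edges of $E_{a,1}$ are then $C^{1,\gamma}$ arcs up to the origin, tangent to the rays of $C$. Each face is a $C^{1,\gamma}$ graph, tangent at the origin, over a curvilinear sector in the plane of the corresponding face of $C$.

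Let $g_i(s)$ be the point at distance $s$ from the origin on the edge tangent to the unit vector $p_i$. On the face of $C$ spanned by $p_i$ and $p_j$, let $\Phi(sp_i+tp_j)$ be the point of the graph that has the same projection as $g_i(s)+g_j(t)$. These maps are $C^{1,\gamma}$, agree on common rays, and have differential equal to the identity at $0$. Undoing the flattening completes the proof. ∎

## 4.3 Small contact angles

We finally prove the second part of Theorem B. Let $\sqrt3/2\le\alpha\le1$, and put
$$\Omega=\{z\ge-y^2\},\qquad E=\{z=|x|/\sqrt3\}\cup\{x=0,\ -y^2\le z\le0\}.$$
The set $E$ is the part in $\Omega$ of a cone $\mathbf Y$ whose spine touches the wall at the origin. We give its upper region the vector $\frac{\sqrt3}2\hat z$, and its two lower regions the vectors $\pm\frac12\hat x$.

The proof of Proposition 5 applies, with $z_w$ replaced by the scalar product of $w$ with the inner normal of $\Omega$. Its topological part is unchanged, because $\Omega$ is homeomorphic to a half-space. The scalar product vanishes for the two lower regions. For the upper region it is at most $\sqrt3/2\le\alpha$, and in a competitor the trace of this region on the wall is covered by the film. Hence $E$ is sliding minimal.

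The tangent cone of $E$ at the origin is $\mathbf V_{\pi/6}$, which is homeomorphic to a plane. But every neighbourhood of the origin in $E$ contains points of type $\mathbf Y$. ∎

# Appendix. Geodesic nets

Let $C=C(W)$ be a minimal cone with a triple line, and let $q^0$ be the collection of vertices of $C\cap\partial B_1$. For $q$ near $q^0$, with the equatorial vertices kept on the equator, let $\mathcal L(q)$ be the weighted length of the geodesic net with vertices $q$. The function $\mathcal L$ is smooth, and $\mathcal L(q^0)=2J(C\cap B_1)$.

**18 Lemma.** *For $q$ near $q^0$ we have $|\mathcal L(q)-\mathcal L(q^0)|\le K|\nabla\mathcal L(q)|^2$.*

*Proof.* Put $\delta=|\nabla\mathcal L(q)|$. For adjacent $w,w'$, let $n_{ww'}$ be the unit normal, close to $w'-w$, to the plane of the corresponding arc.

The gradient of $\mathcal L$ with respect to a triple point has norm $|n_{ww'}+n_{w'w''}+n_{w''w}|$. With respect to an equatorial vertex it has norm $|n_{ww'}\cdot\hat z-(z_{w'}-z_w)|$. The triangles of $P$ form a disc, so there are points $\tilde w$ close to $w$ such that
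$$\tilde w'-\tilde w=n_{ww'}+O(\delta)\ \text{ for all edges},\qquad\tilde w\cdot\hat z=z_w+O(\delta)\ \text{ for all corners}.$$

The horizontal distances between adjacent corners are therefore those of $W$, up to $O(\delta)$. By Theorem A, the projected corners form one non-degenerate triangle, or two with a common side. The only possible inner vertex is the apex for $\mathbf T_+$, and it is determined by its distances to the three corners. Hence there is a rotation $R$ about the vertical axis, close to the identity, with $n_{ww'}=R(w'-w)+O(\delta)$ for all edges.

Every vertex of the net is a transversal intersection of two great circles, so $q=Rq^0+O(\delta)$. The point $Rq^0$ is critical for $\mathcal L$, and $\mathcal L(Rq^0)=\mathcal L(q^0)$. Taylor's formula gives the result. ∎
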